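\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[First-passage percolation on arbitrary graphs]{A first moment formula for first-passage percolation on arbitrary graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study first-passage percolation with exponential passage times on an arbitrary graph with $N$ vertices. We define deterministic lower bounds $t_1\le t_2\le\dots\le t_\infty$ on the expected first-passage time between two vertices. Each is the value of a linear program: $t_1$ is half the effective resistance, and $t_\infty$ is the best bound obtainable by counting pieces of paths. Our main result is that the expected first-passage time is at most $CN^{12/k}t_k$, with $C$ universal. It is therefore determined, on every graph and up to a universal factor, by constraints on $\ln N$ edges at a time. We also prove that the factor tends to one in the high-dimensional regime, without any symmetry or product structure. As applications, we obtain the optimal constant in the Frankston--Kahn--Narayanan--Park bound for paths in this regime, and answer a question of Martinsson.
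\end{abstract}

\maketitle

\section{Introduction}

Let $H=(V,E)$ be a finite loopless graph with $N$ vertices. Edges may be directed or undirected, and parallel edges are allowed. Give the edges independent $\Exp(1)$ passage times $X_e$. Fix distinct vertices $v,w$ such that $w$ can be reached from $v$, and let $T=T_H(v,w)$ be the least total passage time of a path from $v$ to $w$. Paths are always self-avoiding.

Two lower bounds on $T$ are available in this generality. Lyons, Pemantle and Peres \cite{LPP} showed that, in an undirected graph, $\E T$ is at least the effective resistance between $v$ and $w$. This bound looks at one edge at a time and is poor in high dimension. Between antipodal vertices of the $n$-cube the resistance has order $1/n$, whereas $T\to\ln(1+\sqrt2)$ \cite{M16}.

At the other extreme one can count whole paths. If $A$ is the adjacency matrix and $m(x,y,t)=(e^{tA})_{xy}$, then $\P(T\le t)\le m(v,w,t)$. The root $t^*$ of $m(v,w,t)=1$ is called the \emph{critical time}. Fill and Pemantle \cite{FP} proved that it is sharp for the oriented cube. Martinsson \cite{M18} determined the Cartesian powers $G^n$ for which it is sharp, and Schmiegelt and Krug \cite{SK} carried his criterion over to accessibility percolation. When sharpness fails, many fast middle sections hang between a few unlikely initial and final sections, and counting pieces of paths gives a better bound.

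One may ask whether counting the right pieces always finds the first-passage time, and whether the product structure matters. We answer this up to a universal factor for all graphs, and to first order for high-dimensional ones.

A \emph{point} is a pair $z=(e,\tau)\in\Omega=E\times(0,\infty)$, and $\tau=\tau(z)$ is its \emph{weight}. Let $\lambda$ be the product of counting measure and Lebesgue measure on $\Omega$. The weights of the lightest points on the edges, in a Poisson process of intensity $\lambda$, are independent $\Exp(1)$ variables. Define a measure $\Lambda$ on finite subsets of $\Omega$ by
\[
\int g\,d\Lambda=\sum_{j\ge0}\frac1{j!}\int_{\Omega^j}g(\{z_1,\dots,z_j\})\,d\lambda^j .
\]
For a finite set $S$ of points, $|S|$ is its size, $\|S\|$ its total weight, and $\|S\|_{>a}$ the total weight of its points heavier than $a$. A \emph{weighted path} is a set consisting of one point on each edge of a path. It runs from $v$ to $w$ unless other end-points are named.

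For $1\le k\le\infty$, a random finite set $F\subset\Omega$ is \emph{$k$-spread} if
\begin{equation}\label{eq:spread}
\E\sum_{S\subseteq F}g(S)\le\int g\,d\Lambda
\end{equation}
for every measurable $g\ge0$ that vanishes on sets with more than $k$ points. In words, no pattern of at most $k$ points is more frequent in $F$ than in the Poisson process. We say \emph{spread} when $k=\infty$. Put
\begin{equation}\label{eq:tk}
t_k=\inf\{\E\|\Gamma\| : \Gamma\text{ is a $k$-spread random weighted path}\}.
\end{equation}
This is a linear program in the law of $\Gamma$. It involves no random environment.

\begin{proposition}\label{prop:basic}
We have $t_1\le t_2\le\dots\le t_\infty\le\E T$. Moreover:
\begin{enumerate}[label=\roman*)]
\item If $H$ is undirected, $t_1$ is half the effective resistance between $v$ and $w$.
\item $t_\infty\ge\int_0^\infty(1-m(v,w,s))_+\,ds$.
\item With $\gamma$ ranging over weighted paths, and $g\ge0$ over integrable functions vanishing on sets with more than $k$ points,
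\begin{equation}\label{eq:dual}
t_k=\sup_g\Big\{\inf_\gamma\Big(\|\gamma\|+\sum_{S\subseteq\gamma}g(S)\Big)-\int g\,d\Lambda\Big\}.
\end{equation}
\end{enumerate}
\end{proposition}

Formula \eqref{eq:dual} is the first moment method for pieces of paths. One charges a toll $g(S)$ for each piece, solves a deterministic shortest path problem, and subtracts the expected total toll in the Poisson process. Our main result says that this method never loses more than a constant factor, even with pieces of only $\ln N$ edges.

\begin{theorem}\label{thm:main}
There is a universal constant $C$ such that, for every graph with $N$ vertices, all $v,w$ and all $1\le k\le\infty$,
\[
t_k\le\E T\le CN^{12/k}\,t_k .
\]
In particular, $\E T$ and $t_k$ agree up to a universal factor whenever $k\ge\ln N$. Conversely, for all finite $k$ and $n\ge k+2$ there is a graph with $N=kn+2$ vertices on which $\E T\ge\frac14N^{1/(2k+2)}t_k$.
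\end{theorem}

For example, suppose the passage times are only $k$-wise independent. The optimal path is then still $k$-spread. So no dependence that is invisible on $\ln N$ edges can lower the expected first-passage time by more than a universal factor, on any graph.

The factor cannot always be one: a single edge has $t_\infty=1/2$ and $\E T=1$. It does tend to one when the degree $D$ is large and the edges that matter have weights of order $1/D$. We prove this for a slightly larger class of random paths. Let $J(S)$ be the number of connected components formed by the edges of $S$. Call $\Gamma$ \emph{spread up to $Q$} if \eqref{eq:spread} holds for $F=\Gamma$ and all $g\ge0$, with $Q^{J(S)}\Lambda(dS)$ in place of $\Lambda(dS)$.

\begin{theorem}\label{thm:sharp}
For all $\eps>0$ and $Q\ge1$ there are $C$ and $D_0$ with the following property. Let $H$ be a simple graph, either undirected or directed and acyclic, with degrees at most $D$, where $D\ge D_0$. Let $\Gamma$ be a random weighted path that is spread up to $Q$, with $t=\E\|\Gamma\|<\infty$. Then, with $a=\sqrt{\ln D}/D$,
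\begin{align}
\P\big(T\le(1+\eps)t\big)&\ge\exp\Big(-C\,\frac{\ln\ln D}{\ln D}\,Dt\Big),\label{eq:sharp1}\\
\E T&\le(1+\eps)t+C\,\E\|\Gamma\|_{>a}.\label{eq:sharp2}
\end{align}
\end{theorem}

\begin{corollary}\label{cor:sharp}
For a sequence of such graphs with $D\to\infty$, each of the following conditions implies $\E T\sim t_\infty$.
\begin{enumerate}[label=\roman*)]
\item There are spread paths $\Gamma$ with $\E\|\Gamma\|\sim t_\infty$ and $\E\|\Gamma\|_{>a}=o(t_\infty)$.
\item For each $\eps>0$ there is $c>0$ such that eventually $\P(T\le(1-\eps)\E T)\le e^{-cD\E T}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Use \eqref{eq:sharp2} for i). For ii), apply \eqref{eq:sharp1} to a nearly optimal $\Gamma$. If $t_\infty/\E T$ stayed below a constant less than one along a subsequence, the two probability bounds would contradict each other.
\end{proof}

The closest earlier result is that of Frankston, Kahn, Narayanan and Park \cite{FKNP}. They bound the expected minimum weight in a set system by $O(\ell/\kappa)$, provided some random member has at most $\ell$ elements and contains each set $S$ with probability at most $\kappa^{-|S|}$. That bound is one-sided and treats all weights as having the same size. Theorem~\ref{thm:main} is two-sided, and must handle weights of many sizes at once. For $k=\infty$ its proof applies to any set system. Park and Pham \cite{PP} proved a related characterization for suprema of positive processes.

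Our proofs use several known ideas. Spread measures and their repeated fragmentation come from \cite{Tal,ALWZ,FKNP}. Planting and resampling is the method of Mossel, Niles-Weed, Sun and Zadik \cite{MNSZ}, and Rao \cite{Rao} gave a coding form of the argument. Counting overlaps by components appears in \cite{KNP}. Paying $\ln N$ to condition on an intermediate vertex is borrowed from derandomization \cite{NZ}.

\subsection{Application: The optimal constant for spread families of paths}

\begin{corollary}\label{cor:e}
Consider graphs as in Theorem~\ref{thm:sharp} with $D\to\infty$. Let $\gamma$ be a random path from $v$ to $w$ that contains each edge set $S$ with probability at most $\kappa^{-|S|}$, where $\kappa/D$ is bounded away from zero. Then
\[
\E T\le(1+o(1))\frac{\E|\gamma|}{e\kappa}.
\]
\end{corollary}

\begin{proof}
Fix $h$ and put $\sigma=(h!)^{1/h}/\kappa$. Cut $\gamma$ into blocks of $h$ consecutive edges. Give each block independent weights, uniform on the simplex $\{\tau_1+\dots+\tau_h\le\sigma\}$. For a shorter last block, discard the extra coordinates.

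The density of all $h$ coordinates is $\kappa^h$, and that of any $j$ of them is at most $(h/\sigma)^j\le(e\kappa)^j$. A subset $S$ of the path meets at most $2J(S)$ blocks in between $1$ and $h-1$ edges. The resulting weighted path is therefore spread up to $e^{2h}$. For large $D$ it has no point heavier than $a$. Each weight has mean $\sigma/(h+1)$, which tends to $1/(e\kappa)$ as $h\to\infty$. Now apply \eqref{eq:sharp2}.
\end{proof}

The constant $1/e$ is optimal. A uniform path through the oriented $n$-cube contains $j$ given edges with probability at most $(n-j)!/n!\le(e/n)^j$. Hence $\E T\le1+o(1)$, while $\P(T\le t)\le t^n$. This recovers the theorem of Fill and Pemantle.

\subsection{Application: Cartesian powers}
Write $T_n$ for the first-passage time from $(v,\dots,v)$ to $(w,\dots,w)$ in $G^n$, and $t_\infty^{(n)}$ for the corresponding value of \eqref{eq:tk}. Martinsson asked whether regularity or transitivity of $G$ makes the critical time $t^*$ of $G$ sharp \cite{M18}. Neither does.

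\begin{proposition}\label{prop:cayley}
There are a Cayley graph $G$ of finite degree, vertices $v,w$ and $c>0$ such that $\P(T_n>t^*+c)\to1$.
\end{proposition}

\begin{proof}
Theorem 1.3 of \cite{M18}, which allows infinite graphs of bounded degree, gives the conclusion if
\[
f(s)=\sum_xm(v,x,s)\,m(x,w,t^*-s)\ln m(x,w,t^*-s)
\]
is positive for some $s\in(0,t^*)$. With $r_y=m(y,w,t^*)$, expansion at $s=0$ gives
\[
f(s)=s\sum_{y\sim v}r_y(\ln r_y-1)+o(s).
\]

Let $G$ be the Cayley graph of $\mathbb Z_q*\mathbb Z_2$ generated by the non-identity elements of both factors. Each vertex lies in one $q$-clique and on one bridge. Let $vu$ be a bridge and let $w\ne u$ lie in the clique of $u$. Write $t=t^*$ and let $q\to\infty$.

Counting walks inside that clique gives $r_u\ge(e^{(q-1)t}-1)/q$. It also gives $1=m(v,w,t)\ge\int_0^t(e^{(q-1)s}-1)q^{-1}ds$, so $t=O(\ln q/q)$.

In a walk from $v$ to $w$, the last crossing of $vu$ and the final step are forced. So there are at most $\ell q^{\ell-2}$ such walks of length $\ell$, and $1\le te^{qt}/q$. From a neighbour $y\ne u$ of $v$, the step before that crossing is forced as well, so $r_y\le te^{qt}/q^2$. Thus $r_u\to\infty$ and $\sum_{y\ne u}r_y=O(tr_u)$. Since $r\ln(1/r)\le2r\ln q+q^{-2}$,
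\[
\sum_{y\sim v}r_y(\ln r_y-1)\ge r_u\big(\ln r_u-1-O(t\ln q)\big)-q^{-1}>0
\]
for large $q$.
\end{proof}

In contrast, $t_\infty$ needs no criterion.

\begin{corollary}\label{cor:powers}
If $G$ is finite, simple, undirected and connected, then $t_\infty^{(n)}$ converges, and $T_n$ converges in $L^1$ to the same limit.
\end{corollary}

\begin{proof}
We first show that
\begin{equation}\label{eq:super}
\P(T_{n+n'}\le t)\ge\P(T_n\le t)\,\P(T_{n'}\le t).
\end{equation}
Let $\phi_s(B)$ be the probability that the Richardson model on $G^{n+n'}$, started from the set $B$, infects the target by time $s$. This is the probability that $B$ meets a certain random set. So the gain from adding several vertices to $B$ is at most the sum of the gains from adding them singly. Let $\xi,\xi'$ be independent Richardson models on $G^n$ and $G^{n'}$. A jump of $\xi\times\xi'$ adds at once a set of vertices that the model on the product would add one at a time, each at the same rate. Hence $\phi_{t-s}(\xi_s\times\xi'_s)$ is a supermartingale, which gives \eqref{eq:super}.

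By \cite[Theorem 1.9]{M18}, the mean first-passage time between vertices at distance $r$ in the $n$-cube is $\vartheta(r/n)+o(1)$, uniformly in $r$. Here $\vartheta$ is continuous and increasing, and $\vartheta(0)=0$. Moving through cubes contained in $G^n$, we see that vertices differing in at most $r$ coordinates have mean first-passage time at most $\operatorname{diam}(G)\vartheta(r/n)+o(1)$.

Call $t$ \emph{attainable} if for every $\delta>0$ there is $m$ with $\P(T_m\le t)\ge e^{-\delta m}$. We claim that then $\limsup\E T_n\le t$. Fix a small $\delta$ and such an $m$, and write $n=jm+r$ with $2\delta n\le r\le3\delta n$. Freezing the last $r$ coordinates at values in $\{v,w\}$ gives $2^r$ disjoint copies of $G^{jm}$. By \eqref{eq:super}, with probability $1-o(1)$ one of them is crossed in time $t$. Use an independent $\Exp(\eta)$ environment to join the ends of that copy to our two vertices, or to join them directly if there is no such copy. The minimum of the two environments is $\Exp(1+\eta)$, so
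\[
\E T_n/(1+\eta)\le t+2\eta^{-1}\operatorname{diam}(G)\vartheta(3\delta)+o(1).
\]
The claim follows by letting $\delta\to0$ and then $\eta\to0$.

By \eqref{eq:sharp1}, every $t>t^\circ:=\liminf t_\infty^{(n)}$ is attainable. Since $t_\infty^{(n)}\le\E T_n$, both sequences converge to $t^\circ$. Then no $t<t^\circ$ is attainable, so $\P(T_n\le t)\to0$ for such $t$. Together these give convergence in $L^1$.
\end{proof}

\subsection{Reading instructions}
Section~\ref{sec:basic} proves Proposition~\ref{prop:basic} and the converse part of Theorem~\ref{thm:main}. Section~\ref{sec:resample} contains the inequality behind both upper bounds. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, and Theorem~\ref{thm:sharp} in Section~\ref{sec:sharp}.

\section{Proofs of basic properties}\label{sec:basic}

We use two facts without comment. A subset of a $k$-spread set is $k$-spread, however it is chosen. Multiplying all weights by $c$ multiplies the frequency of a pattern $S$, relative to $\Lambda$, by $c^{-|S|}$.

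\begin{proof}[Proof of Proposition~\ref{prop:basic}]
The set $\{(e,X_e):e\in E\}$ is spread, since exponential densities are at most one. The optimal path is a subset of it, so $t_\infty\le\E T$. Monotonicity in $k$ is clear.

i) Suppose a $1$-spread path uses $e$ with probability $\theta_e$. Its weight on $e$ has density at most one and mass $\theta_e$, so it contributes at least $\theta_e^2/2$ to $\E\|\Gamma\|$. The path defines a unit flow bounded by $\theta$, and Thomson's principle gives the lower bound. Conversely, the unit current flow is acyclic, so it is the mean of a random path. Give each edge $e$ of this path a weight uniform on $[0,\theta_e]$.

ii) For spread $\Gamma$ we have $\P(\|\Gamma\|\le s)\le\sum_\gamma s^{|\gamma|}/|\gamma|!\le m(v,w,s)$.

iii) The inequality $\ge$ follows from \eqref{eq:spread}. For the other one, allow weights in $[0,\infty]$, so that the laws $\nu$ of weighted paths form a compact convex set. For each set of at most $k$ edges, let $g$ be a continuous function of the weights with compact support in $[0,\infty)^{|S|}$. The expression
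\[
\int\Big(\|\gamma\|+\sum_{S\subseteq\gamma}g(S)\Big)\,d\nu-\int g\,d\Lambda
\]
is affine in both variables and lower semicontinuous in $\nu$. Its supremum over $g$ is $\int\|\gamma\|\,d\nu$ if $\nu$ is $k$-spread, and infinite otherwise. The minimax theorem completes the proof.
\end{proof}

\begin{proof}[Proof of the converse part of Theorem~\ref{thm:main}]
Place $k$ layers of $n$ vertices between $v$ and $w$, with all forward edges between consecutive layers. Take a uniform path with independent weights uniform on $[0,1/n]$. Any $j\le k$ of its $k+1$ edges cover at least $j$ inner vertices, so this path is $k$-spread. Thus $t_k\le(k+1)/(2n)$.

On the other hand, $\P(T\le s)\le n^k(es/(k+1))^{k+1}$, which is at most $1/4$ for $s=(k+1)n^{-k/(k+1)}/(2e)$. Hence $\E T\ge\frac14n^{1/(k+1)}t_k$, and $N\le n^2$.
\end{proof}

\begin{lemma}\label{lem:hops}
If $H$ is simple with degrees at most $D$, and $\Gamma$ is spread up to $Q$, then
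\[
\E|\Gamma|+\ln(D/Q)\le2eD\,\E\|\Gamma\|.
\]
\end{lemma}

\begin{proof}
At most $D^{\ell-1}$ paths of length $\ell$ join two given vertices. Therefore
\[
\E\exp\big(|\Gamma|-2eD\|\Gamma\|\big)\le Q\sum_{\ell\ge1}D^{\ell-1}(2D)^{-\ell}=Q/D.
\]
Apply Jensen's inequality.
\end{proof}

\section{Resampling a planted set}\label{sec:resample}

Let $F$ be a random set of points of bounded size whose law has density $p$ with respect to $\Lambda$. The measure $g\mapsto\E\sum_{S\subseteq F}g(S)$ then has density
\[
q(S)=\int p(S\cup R)\,\Lambda(dR).
\]
Almost surely no subset of $F$ lies in a given $\Lambda$-null set. So an almost everywhere bound on $q$ holds for all subsets of $F$.

Let $\rho\ge0$ be a bounded function on $\Omega$ with $\E\sum_{z\in F}|\ln\rho(z)|<\infty$, and write $\rho(S)=\prod_{z\in S}\rho(z)$. Let $\Pi$ be an independent Poisson process of intensity $\rho\lambda$, and put $Z=F\cup\Pi$. To \emph{resample} $F$ is to draw a conditionally independent copy $F'$ of $F$ given $Z$. Then $F'$ has the law of $F$, and $F'\subseteq F\cup\Pi$. Any data attached to $F$ and jointly independent of $\Pi$, such as a path through its edges, is resampled along with it.

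The next lemma says that the overlap $F\cap F'$ can be large only if it is expensive to describe.

\begin{lemma}\label{lem:resample}
Let $\psi(S,F)$ be bounded away from zero and infinity, and suppose that $\sum_{S\subseteq F}\psi(S,F)q(S)\le B$ almost surely. Let $\mathcal D\ge0$ be the relative entropy of the law of $Z$ with respect to that of $\Pi$. Then
\[
\mathcal D+\E\ln\rho(F\cap F')\le\ln B+\E\ln\frac1{\psi(F\cap F',F)}.
\]
\end{lemma}

\begin{proof}
By the multivariate Mecke formula \cite[Theorem 4.4]{LP}, for every $g\ge0$,
\[
\E g(F,Z)=\E\sum_{S\subseteq\Pi}\frac{p(S)}{\rho(S)}\,g(S,\Pi).
\]
So $Z$ has density $L(Z)=\sum_{S\subseteq Z}p(S)/\rho(S)$ with respect to the law of $\Pi$, and $\mathcal D=\E\ln L(Z)$. Also, given $Z$, we have $F'=S$ with probability $p(S)/(\rho(S)L(Z))$.

Put $U=L(Z)\,\rho(F\cap F')\,\psi(F\cap F',F)$. Splitting $F'$ into its parts in $F$ and in $\Pi$,
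\[
\E[U\mid F,\Pi]=\sum_{S\subseteq F}\psi(S,F)\sum_{R\subseteq\Pi}\frac{p(S\cup R)}{\rho(R)}.
\]
The inner sum has mean at most $q(S)$ over $\Pi$. Hence $\E U\le B$, and $\E\ln U\le\ln B$ by Jensen's inequality.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We start with a spread path whose points are all missing from the environment. We then reveal the environment in rounds, and in each round resample the path so that the expected number of missing points halves.

Two devices are needed. Heavy points can stay missing for many rounds, so we reveal very little of the environment at their weights until few points remain. And to use only $k$-point constraints, we resample the path in blocks with fixed end-points.

We prove a version in which some edges are already paid for, since Section~\ref{sec:sharp} needs it.

\begin{proposition}\label{prop:complete}
Let $1\le k\le\infty$, $0<\delta\le1$ and $K=e^{3+4/\delta}N^{12/k}$. Fix prices $b_e\in[0,\infty]$, and let $T'$ be the first-passage time for the weights $\min(b_e,X_e)$. Let $\gamma$ be a random path from $v$ to $w$, and let $F$ be a $k$-spread set of points on distinct edges of $\gamma$. Write $\gamma\setminus F$ for the other edges of $\gamma$. Then, for every $R\in[0,\infty)$,
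\[
\E\min(T',R)\le\E\sum_{e\in\gamma\setminus F}b_e+225K\,\E\|F\|+\delta R.
\]
\end{proposition}

\begin{proof}
We may assume that the right-hand side is finite.

\emph{The rounds.} Put $n_i=2^{-i}\E|F|$, and let $m\ge0$ be the first index with $n_m\le\delta$. Then $n_i>\delta/2$ for $1\le i\le m$. Define the \emph{rank} of a point by
\[
u(z)=\E\,|\{z'\in F:\tau(z')>\tau(z)\}|.
\]
It is a continuous decreasing function of the weight, and
\begin{equation}\label{eq:rank}
\E\,|\{z\in F:u(z)\le y\}|=y\qquad(0\le y\le n_0).
\end{equation}
Set $\rho_i(z)=K\min(1,u(z)/n_i)$ and $h_i=\rho_1+\dots+\rho_i$, with $h_0=0$.

Take a Poisson process of unit intensity on $\Omega\times(0,\infty)$, independent of $(\gamma,F)$. Give its element $(z,h)$ the price $K\tau(z)(1+h/K)^2$. On each edge, the elements of price at most $s$ have total intensity $s$. So we may take $X_e$ to be the least price on $e$.

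In round $i$ we reveal the elements with $h_{i-1}(z)<h\le h_i(z)$. Their projections form a Poisson process $\Pi_i$ of intensity $\rho_i\lambda$, independent of the earlier rounds. A point $z\in\Pi_i$ has price at most
\[
c_i(z)=K\tau(z)\big(1+h_i(z)/K\big)^2 .
\]
Let $\mathcal F_i$ be generated by the elements revealed in the first $i$ rounds. Let $b_e^i$ be the minimum of $b_e$ and their prices on $e$.

Starting from $(\gamma_0,F_0)=(\gamma,F)$, we construct paths $\gamma_i$ and sets $F_i\subseteq F_{i-1}$ on distinct edges of $\gamma_i$ such that
\begin{gather}
\E|F_i|\le n_i,\label{eq:size}\\
\E\sum_{e\in\gamma_i\setminus F_i}b^i_e\le\E\sum_{e\in\gamma_{i-1}\setminus F_{i-1}}b^{i-1}_e+\E\sum_{z\in F_{i-1}\setminus F_i}c_i(z).\label{eq:cost}
\end{gather}

\emph{One round.} Since $F_{i-1}\subseteq F$ and $F$ is independent of $\mathcal F_{i-1}$, the set $F_{i-1}$ is $k$-spread conditionally on $\mathcal F_{i-1}$. If it has at most $k$ points, regard $\gamma_{i-1}$ as a single block. Otherwise cut $\gamma_{i-1}$ into $\lceil|F_{i-1}|/k\rceil$ consecutive blocks, each carrying at most $k$ of these points.

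The \emph{type} of a block is $\alpha=(j,x,y)$ if it is the $j$th block and runs from $x$ to $y$. There are at most $N^3$ types. Let $\pi_\alpha$ be the probability, given $\mathcal F_{i-1}$, that a block of type $\alpha$ is present. Conditionally on $\mathcal F_{i-1}$ and on its presence, the set $F_\alpha$ of points on this block has $q\le1/\pi_\alpha$.

Under this conditional law, resample $F_\alpha$ together with its block, using $\Pi_i$. We get a new block from $x$ to $y$ carrying a set $F'_\alpha\subseteq F_\alpha\cup\Pi_i$. Do this for each block present. Concatenate the new blocks and erase loops to obtain $\gamma_i$. Let $F_i$ consist of those points of
\[
\widetilde F=\bigcup_\alpha(F_\alpha\cap F'_\alpha)
\]
that survive the erasure.

Each new block has the same conditional law as the old one. So the expected sum of $b^{i-1}_e$ over its edges without points is unchanged, and so is the expected sum of $c_i$ over its points. The points of $F'_\alpha\setminus F_\alpha$ lie in $\Pi_i$, so their edges now cost at most $c_i$. The expected cost therefore rises by at most
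\[
\E\sum_{z\in F_{i-1}}c_i(z)-\E\sum_{z\in\widetilde F}c_i(z),
\]
which proves \eqref{eq:cost}.

For \eqref{eq:size}, apply Lemma~\ref{lem:resample} to each block with $\psi=2^{-|F_\alpha|}$ and $B=1/\pi_\alpha$. Multiplying by $\pi_\alpha$, summing and taking expectations gives
\begin{equation}\label{eq:round}
\E\sum_{z\in\widetilde F}\ln\rho_i(z)\le\ln2\cdot\E|F_{i-1}|+\E\sum_\alpha\pi_\alpha\ln\frac1{\pi_\alpha}.
\end{equation}
By \eqref{eq:rank}, the left-hand side is at least
\[
\ln K\cdot\E|\widetilde F|-\int_0^{n_i}\ln(n_i/y)\,dy=\ln K\cdot\E|\widetilde F|-n_i .
\]
To bound the last term in \eqref{eq:round}, use $\pi\ln(1/\pi)\le\pi\ln(1/r)+r$, with $r=1$ for the type $(1,v,w)$ and $r=N^{-3}$ for the others. Other types occur only if $|F_{i-1}|>k$, and then there are at most $2|F_{i-1}|/k$ blocks. So that term is at most $2+6n_{i-1}\ln N/k$. Since $n_{i-1}=2n_i$ and $2\le4n_i/\delta$,
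\[
\ln K\cdot\E|\widetilde F|\le n_i\Big(1+2\ln2+\frac4\delta+\frac{12\ln N}k\Big)\le n_i\ln K .
\]
This proves \eqref{eq:size}.

\emph{The total cost.} In \eqref{eq:cost}, each point of $F$ is charged at most once, in the round when it leaves. For $j\ge1$ let $A_j=\{z:n_j<u(z)\le n_{j-1}\}$, and let $\tau_j$ be the supremum of the weights in $A_j$. Almost surely $F\subseteq\bigcup_jA_j$. By \eqref{eq:rank}, $F$ has on average $n_j/2$ points in $A_{j+1}$, and their weights are at least $\tau_j$. Hence
\begin{equation}\label{eq:levels}
\sum_jn_j\tau_j\le2\,\E\|F\|.
\end{equation}

Let $z\in A_j$. If $i<j$, then $h_i(z)\le2K$, so $c_i(z)\le9K\tau(z)$. These charges have expected sum at most $9K\E\|F\|$.

If $i=j+r$ with $r\ge0$, then $h_i(z)\le(3+r)K$, so $c_i(z)\le K\tau_j(4+r)^2$. On average at most $n_{i-1}=2^{1-r}n_j$ points leave in that round. By \eqref{eq:levels}, these charges have expected sum at most
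\[
K\sum_jn_j\tau_j\sum_{r\ge0}2^{1-r}(4+r)^2=108K\sum_jn_j\tau_j\le216K\,\E\|F\|.
\]

Finally, $\P(F_m\ne\emptyset)\le\delta$ by \eqref{eq:size}, and $T'\le\sum_{e\in\gamma_m}b_e^m$ when $F_m$ is empty. The proposition follows by summing \eqref{eq:cost}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Gamma$ be $k$-spread. Apply the proposition with $F=\Gamma$, $b_e=\infty$ and $\delta=1/4$, so that $T'=T$. Take for $R$ the first-passage time $T''$ in an independent environment $X''$. The weights $2\min(X_e,X''_e)$ are again $\Exp(1)$, so
\[
\E T\le2\,\E\min(T,T'')\le450K\,\E\|\Gamma\|+\tfrac12\E T .
\]
As $\E T<\infty$, the theorem holds with $C=900e^{19}$.
\end{proof}

\section{The case of large degree}\label{sec:sharp}

To prove Theorem~\ref{thm:sharp} we resample once, at intensity just above one. In a simple graph of large degree, two paths that separate take a long time to meet again. Their overlap should thus have few components, which makes it cheap to describe and hence small. This can fail if the path often returns close to itself, so we first remove such returns.

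Let $\eps>0$ be small. It suffices to prove the theorem with $1+O(\eps)$ in place of $1+\eps$, where the implied constant is absolute. Put
\[
M=0\ \text{ for \eqref{eq:sharp1}},\qquad M=225Qe^{3+4/\eps^2}/\eps\ \text{ for \eqref{eq:sharp2}}.
\]
All other implied constants may depend on $\eps$ and $Q$, and $D$ is large in terms of these. By Lemma~\ref{lem:hops},
\begin{equation}\label{eq:Dt}
\E|\Gamma|\le2eDt\qquad\text{and}\qquad\ln D=O(Dt).
\end{equation}

\subsection{Removing shortcuts}
Put $s=\ln D/(10D)$. For a path with vertices $x_0,\dots,x_\ell$, let $p_i$ be the probability that a fresh Poisson process of intensity $2\lambda$ contains a weighted path of weight at most $s$ from $x_i$ to some $x_j$, $j\ne i$.

\begin{lemma}\label{lem:uncrowd}
There is a random weighted path $\widehat\Gamma$, spread up to $Q$, such that
\begin{gather}
\E\|\widehat\Gamma\|+M\,\E\|\widehat\Gamma\|_{>2a}\le(1+\eps)\big((1+2e\eps)t+M\,\E\|\Gamma\|_{>a}\big),\label{eq:hat1}\\
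\E\sum_ip_i=O(D^{-1/4}\cdot Dt).\label{eq:hat2}
\end{gather}
\end{lemma}

\begin{proof}
Define the cost of a set of points by
\[
c(S)=\|S\|+M\|S\|_{>a}+\eps|S|/D .
\]
By \eqref{eq:Dt}, $\E c(\Gamma)\le(1+2e\eps)t+M\E\|\Gamma\|_{>a}=O(t)$.

Let $(\Pi_r)_{r\ge0}$ be increasing Poisson processes of intensities $r\lambda$, independent of $\Gamma$. Let $\Gamma_r$ be a weighted path of least cost in $\Gamma\cup\Pi_r$. Deleting an edge creates at most one new component, so the frequency of a pattern $S$ in $\Gamma_r$ is at most
\[
\sum_{S'\subseteq S}Q^{J(S')}r^{|S\setminus S'|}\le Q^{J(S)}(1+Qr)^{|S|}.
\]
Put $\eta=D^{-1/4}$. As $\E c(\Gamma_r)$ decreases in $r$, there is $r\le\eps/Q$ with
\begin{equation}\label{eq:drop}
\E c(\Gamma_r)-\E c(\Gamma_{r+\eta})=O(\eta t).
\end{equation}
Obtain $\widehat\Gamma$ from $\Gamma_r$ by multiplying all weights by $1+\eps$. It is spread up to $Q$ and satisfies \eqref{eq:hat1}. Lemma~\ref{lem:hops} gives $\E|\widehat\Gamma|=O(Dt)$.

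We split the connections counted by $p_i$ into three kinds. Those with $|j-i|\le\sqrt D$ have expected number at most
\[
2\sqrt D\sum_{h\ge1}D^{h-1}\frac{(2s)^h}{h!}\le2D^{-3/10}.
\]
Those with more than $\ln D$ edges have expected number at most
\[
\sum_{h>\ln D}\frac{(2Ds)^h}{h!}\le D^{-1}e^{2eDs}\le D^{-3/10}.
\]
Hence $p_i\le3D^{-3/10}+p'_i$, where $p_i'$ counts only connections with $|j-i|>\sqrt D$ and at most $\ln D$ edges.

By scaling, $p'_i$ is the probability, given $\Gamma_r$, that $\Pi_{r+\eta}\setminus\Pi_r$ contains such a connection of weight at most $2s/\eta$. Call this a \emph{shortcut} at $i$. It can replace the part of $\Gamma_r$ between $x_i$ and $x_j$: in an undirected graph we may reverse it, and in an acyclic graph $j>i$. A shortcut costs $O(D^{-3/4}\ln D)$, while the part it replaces costs at least $\eps|j-i|/D\ge\eps D^{-1/2}$. So the replacement saves at least $\eps|j-i|/(2D)$.

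Let $I$ be the set of indices with a shortcut, and choose one shortcut at each. The corresponding intervals of indices cover $I$. A minimal subcover splits into two families of disjoint intervals, and one of these families has total length at least $|I|/4$. Using its shortcuts and erasing loops, we find
\[
c(\Gamma_r)-c(\Gamma_{r+\eta})\ge\eps|I|/(8D).
\]
By \eqref{eq:drop}, $\E\sum_ip'_i=\E|I|=O(\eta Dt)$. This proves \eqref{eq:hat2}.
\end{proof}

\subsection{The overlap is small}
Resample $\widehat\Gamma$ using an independent Poisson process $\Pi$ of intensity $(1+\eps)\lambda$. Let $\widehat\Gamma'$ be the new path, and put $F=\widehat\Gamma\cap\widehat\Gamma'$.

The components of $F$ are subpaths of both paths. Along $\widehat\Gamma'$, consecutive components are separated by gaps. Each gap is a weighted path in $\Pi$ between two distinct vertices of $\widehat\Gamma$, and different gaps start at different vertices. At most $\|\widehat\Gamma'\|/s$ gaps have weight above $s$. Since $\Pi$ is independent of $\widehat\Gamma$, the expected number of the others is at most $\E\sum_ip_i$. By \eqref{eq:Dt} and Lemma~\ref{lem:uncrowd},
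\[
\E J(F)\le1+\frac{\E\|\widehat\Gamma\|}s+\E\sum_ip_i=O\Big(\frac{Dt}{\ln D}\Big).
\]

Put $\theta=1/\ln D$ and
\[
\psi(S,\widehat\Gamma)=(\theta^2/Q)^{J(S)}(1+\theta)^{-|\widehat\Gamma|-1}.
\]
A subset of a path is determined by the $2J(S)$ end-points of its components, and $q(S)\le Q^{J(S)}$. So Lemma~\ref{lem:resample} applies with $B=1$, and gives
\begin{equation}\label{eq:small}
\begin{split}
\mathcal D+\ln(1+\eps)\,\E|F|&\le\theta\,(\E|\widehat\Gamma|+1)+\ln(Q/\theta^2)\,\E J(F)\\
&=O\Big(\frac{\ln\ln D}{\ln D}Dt\Big).
\end{split}
\end{equation}

\subsection{Proof of Theorem~\ref{thm:sharp}}
Let $Y_e$ be the least weight of a point of $\Pi$ on $e$. These are independent $\Exp(1+\eps)$ variables.

For \eqref{eq:sharp1}, let $\mathcal A$ be the family of subsets of $\Omega$ that contain a weighted path of weight at most $(1+\eps)\E\|\widehat\Gamma\|$. By Markov's inequality, $\P(\widehat\Gamma\cup\Pi\in\mathcal A)\ge\eps/2$. The entropy inequality gives
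\[
\P(\widehat\Gamma\cup\Pi\in\mathcal A)\,\ln\frac1{\P(\Pi\in\mathcal A)}\le\mathcal D+\ln2 .
\]
Since $\P(\Pi\in\mathcal A)=\P(T\le(1+\eps)^2\E\|\widehat\Gamma\|)$, the claim follows from \eqref{eq:small}, \eqref{eq:Dt}, and \eqref{eq:hat1} with $M=0$.

For \eqref{eq:sharp2}, let $X$ and $X''$ be further independent $\Exp(1)$ environments. Let $T'$ and $T''$ be the first-passage times for $\min(\eps Y_e,X_e)$ and for $X''_e$. The weights $\min(Y_e,X_e/\eps,X''_e/\eps)$ are $\Exp(1+3\eps)$, so
\[
\frac{\E T}{1+3\eps}\le\frac1\eps\,\E\min(T',T'').
\]

Condition on $\Pi$ and $T''$. The set $F$ is contained in $\widehat\Gamma$, which is independent of both. As $J(S)\le|S|$, multiplying the weights of $F$ by $Q$ makes it conditionally spread. Moreover, $F$ lies on $\widehat\Gamma'$, and all other points of $\widehat\Gamma'$ belong to $\Pi$. Apply Proposition~\ref{prop:complete} with $k=\infty$, $\delta=\eps^2$, $b_e=\eps Y_e$ and $R=T''$, and take expectations. By the choice of $M$,
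\begin{align*}
\Big(\frac1{1+3\eps}-\eps\Big)\E T&\le\E\|\widehat\Gamma'\|+M\,\E\|F\|\\
&\le\E\|\widehat\Gamma\|+M\,\E\|\widehat\Gamma\|_{>2a}+2aM\,\E|F|.
\end{align*}
By \eqref{eq:small}, the last term is $O(t\ln\ln D/\sqrt{\ln D})$, which is at most $\eps t$ for large $D$. Now \eqref{eq:hat1} gives \eqref{eq:sharp2}. \qed

\end{document}
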